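# Uniform open image and isogeny estimates for semi-stable abelian varieties over a function field

Claude

*Autonomous unpublished manuscript*

**Abstract –** We answer Serre's uniformity question for semi-stable abelian varieties with trivial endomorphism ring over the function field of a curve, in any characteristic and in all dimensions outside an explicit set of density zero. We also bound the minimal degree of an isogeny, inseparable part included, between semi-stable abelian varieties whose simple factors all degenerate. This bound holds in every dimension and involves heights only through ratios.

*2020 Math. Subj. Classification:* 11G10, 11G50, 11R58, 14G17, 14K02, 14K15.

## Introduction

Fix an algebraically closed field $k$ of characteristic $p\ge0$ and a smooth projective connected curve $C/k$ of genus $\gamma$, and put $K=k(C)$. For a semi-stable abelian variety $A/K$, write $h(A)$ for its differential height and $s(A)$ for its number of places of bad reduction. Griffon, Le Fourn and Pazuki [GLP] describe how $h$ changes along a given isogeny. We study the opposite direction: how far do heights constrain isogenies and Galois representations? In dimension $1$ the answer is uniform.

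**Theorem** ([CH], [GP, Theorem 6.1]). *Let $E/K$ be a non-isotrivial elliptic curve.*

1. *The Galois image on $E[\ell]$ is $\mathrm{SL}_2(\mathbb F_\ell)$ for all primes $\ell\ne p$ beyond a bound depending only on $\gamma$.*
2. *A curve isogenous to $E$ is linked to it by an isogeny of degree at most $49\max(1,\gamma)\,r$, where $r\geq1$ is the ratio between the inseparability degrees of the two $j$-invariants.*

We prove versions of both statements in higher dimension. If $A$ has dimension $g$ and a polarization whose degree is a power of $p$ (principal if $p=0$), let $I(A)$ be the index of the image of $\mathrm{Gal}(K^{\rm sep}/K)$ in $\prod_{\ell\ne p}\mathrm{Sp}_{2g}(\mathbb Z_\ell)$. Call $g$ *exceptional* if $2g$ is one of the numbers
$$56,\qquad \binom{2b}{b}\ \ (b\ge3\text{ odd}),\qquad 2^a\ \ (a\ge5,\ a\equiv1,2 \bmod 4),\qquad \binom{2a}{b}-\binom{2a}{b-2}\ \ (3\le b\le a,\ b\text{ odd}).$$
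The exceptional integers have density zero. Those below $100$ are $7,10,16,24,28,32,55,66$.

**Theorem A.** *Suppose that $g$ is not exceptional. There is a constant $c=c(g,p,\gamma)$ such that the following hold for every principally polarized semi-stable $A/K$ of dimension $g$.*

1. *If $\mathrm{End}_{\bar K}(A)=\mathbb Z$ and $s(A)>0$, then $I(A)\le c$. In particular, the Galois image on $A[\ell]$ is $\mathrm{Sp}_{2g}(\mathbb F_\ell)$ for every prime $\ell>c$ different from $p$.*
2. *In all cases, $I(A)$ is infinite or at most $c$.*

The constant depends neither on the height nor on the conductor. Theorem 5.1 is more precise, and also covers exceptional $g$ when a fixed proportion of the bad places have toric rank at most $4$. Some exceptions to (1) are unavoidable: the Kuga–Satake family of the even unimodular lattice of signature $(2,10)$ has a degenerating factor of dimension $16$ with endomorphism ring $\mathbb Z$ and half-spin monodromy.

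For the second result, define the *Szpiro ratio*
$$\mathrm{Sz}(A)=\sup_{0\ne A'\subset A} h(A')/s(A'),$$
where $A'$ runs over abelian subvarieties. It is understood to be infinite if some $s(A')$ vanishes.

**Theorem B.** *Let $A,B$ be isogenous semi-stable abelian varieties of dimension $g$ over $K$, with $\mathrm{Sz}(A),\mathrm{Sz}(B)\le\sigma<\infty$. There is an isogeny $A\to B$ of degree at most $c(g,\sigma)$. This constant does not depend on $k$, $p$ or $C$.*

Let $h_{\min}(A)$ be the least height in the isogeny class of $A$, and put $\rho(A)=\sup_{0\neq A'\subset A}h(A')/h_{\min}(A')$.

**Corollary C.** *Let $A,B$ be isogenous semi-stable abelian varieties of dimension $g$, each of whose simple factors has a bad place. There is an isogeny $A\to B$ of degree bounded in terms of $g,p,\gamma$ and an upper bound for $\rho(A),\rho(B)$. There is also one whose degree has prime-to-$p$ part bounded in terms of $g,p,\gamma$.*

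The ratio $\rho$ plays the role of $r$ above. The Frobenius twists $B=A^{(p^m)}$ show that it cannot be dropped.

Open image theorems for a single abelian variety go back to Serre [Se]. Hall [Ha] used a degenerate fibre for this purpose, and [CHT] treats a fixed variety in characteristic $p$. Uniform results for products of elliptic curves appear in [BT], [CS] and [Sa]. In arbitrary dimension and characteristic $0$, Looper–Yap [LY] and then Gao–Gu [GG] bounded rational torsion uniformly.

Here is an outline of the argument. A variety of minimal height satisfies a Szpiro inequality, so it has many bad places. As in Hindry–Silverman [HS], these places are the source of uniformity. As in [LY], we study a sequence of counterexamples along an ultrafilter, but we work on the moduli space. The sequence is Zariski dense in some subvariety $X$. Counting sections on covers of $X$ shows that its limiting $\ell$-adic monodromy contains a whole ideal of the monodromy algebra of $X$. A slope argument shows that this ideal detects all endomorphisms, which gives Theorem B.

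Since Theorem B does not involve the genus, it applies to covers of $C$ of arbitrarily large degree, provided that many bad places split in them. This forces the mod $\ell$ monodromy to be irreducible with simple Lie algebra, and a classification finishes the proof.

The constants are not effective. The method leaves Theorem A open for general $A$ that is not semi-stable, and leaves part (2) open in exceptional dimensions.

**Plan of the paper –** Section 1 collects facts on heights, and Section 2 proves the Szpiro inequality. Section 3 contains the two monodromy arguments. Theorem B and Corollary C are proved in Section 4, and Theorem A in Section 5.

**General notation –** All abelian varieties over $K$ are semi-stable. Subvarieties and homomorphisms are defined over the base field. We write $\mathrm{disc}(A)$ for the absolute discriminant of $\mathrm{End}(A)$ under the form $\mathrm{Tr}(\phi\psi\mid V_\ell A)$. "Almost all $i$" refers to a fixed non-principal ultrafilter on $\mathbb N$.

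## 1. Preliminaries on heights

**1.1. Variation of the height –** The height is a non-negative integer. It is additive in products, invariant under duality and under isogenies of degree prime to $p$, and multiplied by $[K':K]$ under a finite extension $K'/K$. Moreover $h(A^{(p)})=p\,h(A)$. For these facts see [GLP, §§1, 2, 4].

We use two further results of that paper. For an abelian subvariety $B\subset A$, its Theorem 7.9 gives
$$h(B)+h(A/B)\le h(A).\tag{1.1}$$
Let $\Omega_A$ be the Hodge bundle and $\mathrm{Lie}_A$ its dual. If $p>0$, a subbundle $\mathcal G\subset \mathrm{Lie}_A$ stable under the $p$-th power map corresponds to a subgroup $G$ of the kernel of Frobenius, and its Proposition 4.8 gives
$$h(A/G)=h(A)-(p-1)\deg\mathcal G.\tag{1.2}$$
Call $A$ *minimal* if $h(A)=h_{\min}(A)$. This always holds when $p=0$.

**Lemma 1.1.**

(a) *If $p>0$, every $A$ is linked to a minimal variety by an isogeny of $p$-power degree.*

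(b) *Abelian subvarieties of a minimal variety are minimal.*

(c) *We have $\mathrm{Sz}(A_1\times A_2)\le \mathrm{Sz}(A_1)+\mathrm{Sz}(A_2)$, and $\mathrm{Sz}(A_{K'})\le[K':K]\,\mathrm{Sz}(A)$ for $K'/K$ finite Galois.*

*Proof.* (a) Factor an isogeny to a minimal variety as one of $p$-power degree followed by one of degree prime to $p$. The second preserves the height.

(b) If $B_0$ is isogenous to $B\subset A$ and has smaller height, then $B_0\times A/B$ is isogenous to $A$ and has smaller height by (1.1).

(c) A subvariety $B\subset A_1\times A_2$ lies in the product of its projections $B_1,B_2$. Hence $h(B)\le h(B_1)+h(B_2)$, while $s(B_j)\le s(B)$. For $B\subset A_{K'}$, let $B_0\subset A$ be the sum of its conjugates. Then $h(B)\le[K':K]h(B_0)$, and $B$ has a bad place above each bad place of $B_0$. ∎

**1.2. The moduli space –** Fix $g$ and $n\in\{3,5\}$. Let $M$ be the moduli scheme over $\mathbb Z[1/n,\zeta_n]$ of principally polarized abelian varieties of dimension $g$ with symplectic level $n$. By [FC, IV.6.7, V.2.5, V.5.8], it has a smooth projective compactification $\overline M$ with the following properties.

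- The boundary $\partial$ is a relative simple normal crossings divisor.
- The universal family extends to a semi-abelian scheme, whose toric rank is constant and positive on each connected boundary stratum.
- If $\omega$ is its Hodge line bundle, some $\omega^{a}(-\partial')$ is ample, with $\partial'\ge0$ supported on $\partial$.

Blowing up the intersection of two boundary components preserves these properties. We call any compactification obtained by such blow-ups a *model*.

A point $P\in M(K)$ extends to $f:C\to\overline M$, with $\deg f^*\omega=h(P)$. By the third property, each line bundle $L$ on a model admits a constant $a_L$, independent of $k,C,P$, such that
$$\deg f^*L\le a_L\,h(P).\tag{1.3}$$

## 2. Abelian varieties of minimal height

Boundedness up to $p$-power isogeny over a fixed curve is due to Bakker, Shankar and Tsimerman [BST]. We need a bound linear in $s(A)$. The use of quotients by destabilizing subbundles follows Rössler [Rö] and Yuan [Yu].

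**Proposition 2.1.** *If $\dim A\le g$, then $h_{\min}(A)\le c_1(g,p)\,(\gamma+s(A))$.*

*Proof.* For $p=0$ this is the Arakelov inequality [De2]. Assume that $p>0$ and that $A$ is minimal. Put $b=2g\gamma$, and let $\mathrm{Fr}$ be the Frobenius of $C$. For a bundle $\mathcal E$ of rank at most $g$, it follows from [Su] that
$$\mu_{\max}(\mathrm{Fr}^*\mathcal E)\le p\mu_{\max}(\mathcal E)+b,\qquad \mu_{\min}(\mathrm{Fr}^*\mathcal E)\ge p\mu_{\min}(\mathcal E)-b.$$

Suppose that the maximal destabilizing subbundle $\mathcal G$ of $\mathrm{Lie}_A$ has slope greater than $b$. Then the $p$-th power map $\mathrm{Fr}^*\mathcal G\to\mathrm{Lie}_A$ vanishes, and (1.2) contradicts minimality. Thus $\mu_{\max}(\mathrm{Lie}_A)\le b$. The same holds for $A^\vee$, which is also minimal.

The logarithmic de Rham bundle is an extension $0\to\Omega_A\to\mathcal H\to\mathrm{Lie}_{A^\vee}\to0$. Its connection $\nabla$ has logarithmic poles on the set $S$ of bad places (see [FC, III.9], [TV]). Let $\mu_1>\dots>\mu_t$ be the Harder–Narasimhan slopes of $\Omega_A$, and put $\mu_{t+1}=0$. It suffices to prove, for $1\leq j\leq t$, that
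$$\mu_j\le p\max(\mu_{j+1},0)+b+2\gamma+s(A).$$

Suppose that this fails for some $j$, and let $\mathcal N\subset\Omega_A$ be the part with slopes $\ge\mu_j$. Comparing slopes shows that the linear maps
$$\mathcal N\to(\mathcal H/\mathcal N)\otimes\Omega^1_C(S),\qquad \mathcal N\to\mathrm{Fr}^*(\Omega_A/\mathcal N),$$
induced by $\nabla$ and by the dual of the $p$-th power map, both vanish. So $\mathcal N$ is horizontal, and its annihilator in $\mathrm{Lie}_A$ defines a subgroup $G$. For $B=A/G$, formula (1.2) gives
$$h(B)=p\,h(A)-(p-1)\deg\mathcal N<p\,h(A).$$

We claim that $B$ has zero Kodaira–Spencer class. Let $\mathbb D(A)$ be the contravariant Dieudonné module over a Cohen ring of $K$ with Frobenius lift $\varphi$ [BBM]. The preimage $\mathrm{Fil}\,\mathbb D(A)$ of the Hodge subspace is characterized by $\varphi^*\mathrm{Fil}\,\mathbb D(A)=V\mathbb D(A)$. The operator $V$ identifies the Dieudonné module of the kernel of Frobenius with $\varphi^*\Omega_{A,K}$, and its quotient $\mathbb D(G)$ with $\varphi^*(\Omega_A/\mathcal N)_K$. Since $\mathbb D(B)=\ker(\mathbb D(A)\to\mathbb D(G))$, we get $V\mathbb D(B)=\varphi^*\widetilde{\mathcal N}$, where $\widetilde{\mathcal N}$ is the preimage of $\mathcal N_K$ in $\mathbb D(A)$. Thus $\mathrm{Fil}\,\mathbb D(B)=\widetilde{\mathcal N}$ is horizontal, as claimed.

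Let $x\in K$ be a separating element. The derivation $d/dx$ now lifts uniquely to a vector field on $B$ tangent to the zero section. Its $p$-th power is vertical and vanishes at the origin, so it is zero. By Cartier descent, $B$ is defined over $K^p$. Hence $B\simeq A_1^{(p)}$ for some $A_1/K$. This variety is isogenous to $A$ and has height $h(B)/p<h(A)$, a contradiction. ∎

## 3. Monodromy of sequences with many bad places

**3.1. The limit of a sequence –** Let $K_i=k_i(C_i)$ be function fields as above, whose characteristics may vary, and let $P_i\in M(K_i)$. Let $S_i$ be a non-empty set of bad places of $P_i$, and assume that
$$h(P_i)/|S_i|\ \text{ is bounded}.\tag{3.1}$$
Fix a prime $\ell$ invertible in almost all $k_i$.

Let $k^*\subset K^*$ be the ultraproducts of the $k_i$ and the $K_i$. The $P_i$ define a point of $M(K^*)$. Let $F\subset K^*$ be the function field of its Zariski closure in $M_{k^*}$, and let $\mathcal A/F$ be the corresponding abelian variety. The level structure ensures that all its geometric endomorphisms are defined over $F$.

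Put $V=V_\ell\mathcal A$. Let $H\subset\Gamma\subset\mathrm{GL}(V)$ be the images of the absolute Galois groups of $K^*$ and $F$. By Łoś's theorem, for each $m$, the group $H \bmod \ell^m$ is the Galois image on $P_i[\ell^m]$ for almost all $i$. The Lie algebra $\mathfrak g$ of $\Gamma$ is semisimple, by Deligne's theorem on geometric monodromy [De1, 3.4.13].

At a divisorial valuation of $F/k^*$ where $\mathcal A$ has bad reduction, the image of inertia is topologically generated by an element $1+N$. Here $N^2=0$, and the rank of $N$ is the toric rank. We call such an $N$ a *boundary operator*.

**Proposition 3.1.** *There is a boundary operator $N$ such that $\mathrm{Lie}(H)$ contains the ideal $\mathfrak n\subset\mathfrak g$ generated by $N$. For almost all $i$, its rank is the toric rank of $P_i$ at some place of $S_i$.*

*Proof.* *Step 1: choice of a model.* Let $f_i:C_i\to\overline M$ extend $P_i$. By (1.3) and (3.1), the divisor $f_i^*\partial$ has bounded multiplicity at half of the places of $S_i$. So there are subsets $S_i'\subset S_i$, with $|S_i|/|S_i'|$ bounded, on which the multiplicities along the components of $\partial$ form one fixed vector, for almost all $i$.

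Among all models and all such subsets, minimize the sum of the entries of this vector. If two entries were positive, blowing up the intersection of the two components would lower the sum. Thus the places of $S_i'$ meet a single component $D$, with a fixed multiplicity $e$. Let $D^\circ$ be the complement in $D$ of the other components. Choose a divisor $L$ such that $L$ and $L+D$ are very ample. There is an integer $\Lambda>0$ with
$$\deg f_i^*L<\Lambda|S_i'|\quad\text{for almost all }i.\tag{3.2}$$

Let $X$ be the normalization of the closure of our point in $\overline M_{k^*}$, and put $d=\dim X$. We write $L$ and $D$ also for their pullbacks.

*Step 2: a divisor on a cover of $X$.* Let $\Gamma_m$ be the kernel of $\Gamma$ acting on $\mathcal A[\ell^m]$. The fixed field of $H\Gamma_m$ lies in $K^*$. Let $\pi:Y\to X$ be the normalization in this field, of degree $\delta=[\Gamma:H\Gamma_m]$.

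Let $M'\to M_{k^*}$ be the cover parametrizing bases of the $\ell^m$-torsion modulo $H$, and let $\overline M{}'$ be the normalization of $\overline M_{k^*}$ in it. Then $Y$ is the normalization of a component of $X\times_{\overline M}\overline M{}'$.

The cover $M'$ is tame along $\partial$. By Abhyankar's lemma, $\overline M{}'$ is étale locally dominated by a Kummer cover, in which the preimage of $D$ is irreducible. Hence the irreducible components of the preimage of $D$ in $\overline M{}'$ are disjoint. Let $D'$ be the part of the pullback of $D$ supported on the components whose ramification index divides $e$. It is open and closed in that pullback, so it is Cartier.

Let $\mathcal Z$ be the set of connected components of the preimage of $D$ in $X$ that meet the preimage of $D^\circ$. Let $\Delta$ be the part of the pullback of $D'$ to $Y$ lying over these components. It is again an effective Cartier divisor.

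Any sequence $v_i\in S_i'$ defines a valuation of $K^*$, with centre on $D^\circ$, for which a local equation of $D$ has value $e$. Above $D^\circ$, this equation becomes a unit times an $e'$-th power on $\overline M{}'$, where $e'$ is the ramification index. Therefore $e'$ divides $e$, and the centre of the valuation on $Y$ lies in $\Delta$.

Write $(Y,\Delta)$ as an ultraproduct of pairs $(Y_i,\Delta_i)$. For almost all $i$, Łoś's theorem gives a lift $\tilde f_i:C_i\to Y_i$ of $f_i$ that sends all of $S_i'$ into $\Delta_i$. These lifts define the generic point of $Y$. So a non-zero section of a line bundle on $Y$ pulls back to a non-zero section on almost every $C_i$. In particular $\deg \tilde f_i^*\Delta_i\ge|S_i'|$, and (3.2) implies
$$H^0\big(Y,\,r(L-\Lambda\Delta)\big)=0\quad\text{for all }r\ge1.\tag{3.3}$$
We also see that $\Delta\ne0$, so $d\ge1$.

*Step 3: the degree of $\Delta$.* Consider the finitely many prime divisors $E\subset X$ whose generic point maps to $D^\circ$. Let $\tau_E$ generate the image of inertia at $E$. Let $\theta_m$ be the maximum, over these $E$, of the proportion of $\Gamma/H\Gamma_m$ fixed by $\tau_E^e$. We claim that
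$$(\Delta\cdot L^{d-1})_Y\le\theta_m\,\delta\,(D\cdot L^{d-1})_X.\tag{3.4}$$

Let $Z\in\mathcal Z$ and $x\in Z$. Over the strict henselization of $X$ at $x$, which is integral, $Y$ splits into local pieces. Let $\delta'(x)$ be the sum of the generic degrees of the pieces whose closed point lies in $\Delta$. The splitting spreads to an étale neighbourhood, and $\Delta\cap\pi^{-1}(Z)$ is open and closed in $\pi^{-1}(Z)$. Hence $\delta'$ is constant on $Z$, and $\pi_*\Delta=\delta'D$ along $Z$.

Now take for $x$ the generic point of one of the divisors $E\subset Z$. The local pieces correspond to the orbits of $\tau_E$ on $\Gamma/H\Gamma_m$. A piece meeting $\Delta$ is a component of the pullback of a cyclic cover of degree dividing $e$, so its orbit is fixed pointwise by $\tau_E^e$. Thus $\delta'\le\theta_m\delta$, which proves (3.4).

*Step 4: counting sections.* We have $\mathcal O_\Delta(\Delta)\simeq\mathcal O_\Delta(D)$. Since $L$ and $L+D$ are globally generated, $\mathcal O_\Delta(rL-j\Delta)$ embeds in $\mathcal O_\Delta((1+\Lambda)rL)$ for $0\le j<\Lambda r$. Filtering by the order of vanishing along $\Delta$ and using (3.3), we obtain
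$$h^0(Y,rL)\le\Lambda r\;h^0\big(\Delta,(1+\Lambda)rL\big).$$
Let $r\to\infty$, apply (3.4), and divide by $\delta$. This gives
$$(L^d)_X\le d\,\Lambda(1+\Lambda)^{d-1}\,\theta_m\,(D\cdot L^{d-1})_X.$$
Hence $\theta_m$ has a positive lower bound independent of $m$.

*Step 5: conclusion.* The sets $\{u\in\Gamma:u^{-1}\tau_E^eu\in H\Gamma_m\}$ decrease with $m$. By Step 4, for some $E$ their intersection has positive Haar measure. Put $N_E=\tau_E-1$. The analytic subset
$$\{u\in\Gamma:\ u^{-1}N_Eu\in\mathrm{Lie}(H)\}$$
then has positive measure, so it contains a coset $u_0\Gamma'$ of an open subgroup. Put $N=u_0^{-1}N_Eu_0$. The span of the $\Gamma'$-conjugates of $N$ is an ideal of $\mathfrak g$ contained in $\mathrm{Lie}(H)$. The assertion about the rank holds because the toric rank is constant on $D^\circ$. ∎

**3.2. The commutant of a boundary ideal –** Let $\mathcal A'$ be the sum of the simple subvarieties of $\mathcal A$ with bad reduction at the valuation defining $N$, and let $\mathcal A''$ be the sum of the others. Then $\mathcal A'\neq0$, and $V=V'\oplus V''$ accordingly.

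**Proposition 3.2.** *We have $V^{\mathfrak n}=V''$ and $\mathrm{End}_{\mathfrak n}(V')=\mathrm{End}(\mathcal A')\otimes\mathbb Q_\ell$.*

*Proof.* Descend $\mathcal A$, its endomorphisms and the valuation to a finitely generated field $F_0$, with Galois image $\Gamma_0$ normalizing $\Gamma$. After a finite extension, $\Gamma_0$ stabilizes $\mathfrak n$ and each $\mathfrak n$-isotypic component of $V\otimes\overline{\mathbb Q}_\ell$. By Faltings, Zarhin and Mori, every open subgroup of $\Gamma_0$ acts semisimply on $V$, with commutant $\mathrm{End}(\mathcal A)\otimes\mathbb Q_\ell$.

The operator $N$ kills $V''$, hence so does $\mathfrak n$. Let $B\subset\mathcal A'$ be simple. The projector of $V_\ell B$ onto its $\mathfrak n$-invariants commutes with an open subgroup of $\Gamma_0$, so it lies in $\mathrm{End}(B)\otimes\mathbb Q_\ell$. It kills $N(V_\ell B)$, which is the rational Tate module of the toric part of the reduction. But the division algebra $\mathrm{End}(B)\otimes\mathbb Q$ acts faithfully on the rational cocharacters of that non-trivial torus. So the projector is zero, and $V^{\mathfrak n}=V''$.

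Write an isotypic component of $V'\otimes\overline{\mathbb Q}_\ell$ as $W_1\otimes W_2$, where $\mathfrak n$ acts trivially on $W_1$ and irreducibly on $W_2$. Then $N$ is non-zero on $W_2$. We must show that $\mathrm{End}(W_1)\subset\mathrm{End}(\mathcal A')\otimes\overline{\mathbb Q}_\ell$.

*Characteristic $p>0$.* Take a normal projective model of $F_0$ over a finite field, on which our valuation is a divisor. Apply Bertini's theorem to the cover given by the Frattini subgroup of its geometric monodromy group, which is open. We obtain a smooth curve $U$ over a finite field whose monodromy is open in $\Gamma_0$, and whose closure crosses the divisor transversally at a general point $y$. Both $\mathrm{End}(W_1)$ and $\mathrm{End}(W_2)$ are self-dual lisse sheaves on $U$, and their Frobenius eigenvalues are quotients of Weil numbers of weight one.

Fix a valuation of $\overline{\mathbb Q}$ above $p$, and let $w_j(x)$ be the largest slope of $\mathrm{End}(W_j)$ at a closed point $x\in U$. The slopes of an abelian variety lie in $[0,1]$, so
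$$w_1(x)+w_2(x)\le1.$$
We use two facts about a lisse sheaf with algebraic Frobenius eigenvalues on a curve.

- The largest slope attains its maximum at all but finitely many closed points [DK, Theorem 1.3.3(i),(ii)].
- A bound for the slopes at all closed points also bounds the slopes on the inertia invariants at points at infinity [De1, §1.10].

At $y$, a conjugate of $N$ gives a non-zero inertia invariant of $\mathrm{End}(W_2)$ of slope $\pm1$. Hence $w_2(x)\ge1$, and so $w_1(x)=0$, for all but finitely many $x$. By the first fact, $w_1(x)=0$ for every $x$.

This holds for every valuation above $p$. By Kronecker's theorem, the Frobenius eigenvalues on $\mathrm{End}(W_1)$ are roots of unity, and they have bounded degree. By Chebotarev's theorem and semisimplicity, an open subgroup of $\Gamma_0$ acts trivially on $\mathrm{End}(W_1)$. The desired inclusion follows.

*Characteristic $0$.* We may work over $\mathbb C$, at a very general point, with $N$ and $\mathfrak n$ defined over $\mathbb Q$. The Mumford–Tate group is connected and normalizes $\mathfrak g$ [An]. It therefore preserves $\mathfrak n$ and each component $W_1\otimes W_2$. The largest weights $w_j$ of the Hodge cocharacter on $\mathrm{End}(W_j)$ again satisfy $w_1+w_2\le1$.

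If $w_2=0$, the cocharacter centralizes the simple factors of $\mathfrak n_{\mathbb R}$ that act on $W_2$. By the polarization these factors are compact, which contradicts $N|_{W_2}\ne0$. So $w_1=0$. The rational Hodge structure $\mathrm{End}_{\mathfrak n}(V')$ thus has type $(0,0)$, and consists of endomorphisms. ∎

By Łoś's theorem, $\mathcal A'$ and $\mathcal A''$ give subvarieties $P_i'\ne0$ and $P_i''$ of almost every $P_i$. The sum map $P_i'\times P_i''\to P_i$ is an isogeny of fixed degree.

**Corollary 3.3.** *For almost all $i$, we have $\mathrm{Hom}(P_i',P_i'')=0$, and $\mathrm{disc}(P_i')$ divides $\mathrm{disc}(\mathcal A')$.*

*Proof.* A $\mathbb Z$-basis of $\mathrm{End}(P_i')$ stays linearly independent modulo $\ell$ on $P_i'[\ell]$. Take the limit of such bases along the ultrafilter on each $P_i'[\ell^m]$. We get linearly independent endomorphisms of $V'$ that commute with $H$, hence with $\mathfrak n$. By Proposition 3.2, the rank of $\mathrm{End}(P_i')$ is at most that of $\mathrm{End}(\mathcal A')$. In the same way, the rank of $\mathrm{Hom}(P_i',P_i'')$ is at most $\dim\mathrm{Hom}_{\mathfrak n}(V',V'')=0$.

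Łoś's theorem also gives a trace-preserving embedding $\mathrm{End}(\mathcal A')\subset\mathrm{End}(P_i')$. We have just shown that it has finite index. ∎

## 4. Endomorphisms and isogenies

**Theorem 4.1.** *If $\dim A\le g$ and $\mathrm{Sz}(A)\le\sigma$, then $\mathrm{disc}(A)$ is bounded in terms of $g$ and $\sigma$.*

*Proof.* We argue by induction on $g$, for all $\sigma$ at once. Suppose that $A_i/K_i$ satisfy the hypotheses and that $\mathrm{disc}(A_i)\to\infty$.

Choose $n\in\{3,5\}$ invertible in almost all $k_i$, and replace $K_i$ by $K_i(A_i[n])$. The Szpiro ratios stay bounded by Lemma 1.1(c). The discriminants still tend to infinity. Indeed, if a finite group $G$ acts by isometries on a non-degenerate integral lattice $R$, then $|G|R\subset R^G\oplus(R^G)^\perp$. So the discriminant of $R^G$ divides $|G|^{2\,\mathrm{rk}R}$ times that of $R$.

By Zarhin's trick, $P_i=(A_i\times A_i^\vee)^4$ has a principal polarization. It has a level $n$ structure and height $8h(A_i)$. So (3.1) holds with $S_i$ the set of all bad places.

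By Corollary 3.3, $P_i'$ and $P_i''$ have no common isogeny factor. They are therefore stable under the projector $\epsilon$ of $P_i$ onto its first factor $A_i$. Put $A_i'=\epsilon P_i'$ and $A_i''=\epsilon P_i''$. Then $A_i'\times A_i''\to A_i$ is an isogeny of bounded degree. Also $A_i'\ne0$, because $P_i$ is isogenous to $A_i^8$.

The ring $\mathrm{End}(A_i')=\epsilon\,\mathrm{End}(P_i')\,\epsilon$ is an orthogonal direct summand of $\mathrm{End}(P_i')$, so its discriminant is bounded. That of $\mathrm{End}(A_i'')$ is bounded by induction. The endomorphism ring of $A_i'\times A_i''$ is the product of these two rings. An isogeny of bounded degree changes the discriminant by a bounded factor, so $\mathrm{disc}(A_i)$ is bounded for almost all $i$. This is a contradiction. ∎

That bounds on endomorphism rings control isogenies is an idea of Rémond [Ré].

*Proof of Theorem B.* By Lemma 1.1(c) and Theorem 4.1, the order $R=\mathrm{End}(A\times B)$ has bounded rank and discriminant. It therefore belongs to a finite list of orders in semisimple algebras.

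Let $\epsilon_A,\epsilon_B\in R$ be the projectors. The right $R$-lattices $\epsilon_AR$ and $\epsilon_BR$ become isomorphic over $\mathbb Q$, since $A$ and $B$ are isogenous. By the Jordan–Zassenhaus theorem they also belong to a finite list. So there are maps $\epsilon_AR\to\epsilon_BR\to\epsilon_AR$ whose composite is a bounded integer $q\geq1$. These maps are left multiplication by homomorphisms $\phi:A\to B$ and $\psi:B\to A$ with $\psi\phi=[q]$. Hence $\deg\phi\le q^{2g}$. ∎

*Proof of Corollary C.* Proposition 2.1, applied to each subvariety of $A$, gives $\mathrm{Sz}(A)\le c_1(\gamma+1)\rho(A)$, and likewise for $B$. The first assertion follows from Theorem B. For the second, use Lemma 1.1(a) to replace $A$ and $B$ by minimal varieties. These have $\rho=1$ by Lemma 1.1(b). ∎

## 5. End of the proof of Theorem A

We first prove a statement that does not depend on $k$, $p$ or $C$.

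**Theorem 5.1.** *Let $A/K$ be semi-stable of dimension $g$, with $\mathrm{End}_{\bar K}(A)=\mathbb Z$ and a polarization of $p$-power degree (principal if $p=0$). Let $S$ be a non-empty set of bad places with $h(A)\le\sigma|S|$. Assume that $g$ is not exceptional, or that the places of $S$ have toric rank at most $4$. Then $I(A)\le c(g,\sigma)$.*

**5.1. Two lemmas –** The first adapts Zarhin's passage from isogenies to torsion modules [Za].

**Lemma 5.2.** *Let $A/K$ be semi-stable of dimension $g$ with $\mathrm{End}_{\bar K}(A)=\mathbb Z$, and let $S$ be a non-empty set of bad places with $h(A)\le\sigma|S|$. Let $G_1$ be a normal subgroup of the Galois image on $A[\ell]$ that contains the inertia groups at $S$. If $\ell\ne p$ exceeds a constant depending on $g$ and $\sigma$, then $G_1$ acts absolutely irreducibly.*

*Proof.* The places of $S$ are unramified in the fixed field of $G_1$, so they split completely. Passing to this field multiplies $h(A)$ and $|S|$ by the same number. We may thus assume that $G_1$ is the whole image.

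Let $W\subset A[\ell]^2$ be a submodule. Both $A^2$ and $A^2/W$ have height $2h(A)$, and their non-zero subvarieties have bad reduction on $S$. Their Szpiro ratios are at most $2\sigma$ by (1.1). For large $\ell$, Theorem B gives an isogeny $A^2/W\to A^2$ of degree prime to $\ell$. Its composite with the quotient map is a matrix in $M_2(\mathbb Z)$ whose kernel on $A[\ell]^2$ is $W$. Hence $W=A[\ell]\otimes W_0$ for a subspace $W_0\subset\mathbb F_\ell^2$.

Applied to submodules of $A[\ell]\times0$, this shows that $A[\ell]$ is irreducible. Applied to graphs, it shows that the commutant is $\mathbb F_\ell$. ∎

The second is the classical description of representations with a quadratic element.

**Lemma 5.3.** *Let $\mathfrak s\subset\mathfrak{sp}_{2g}$ be an irreducible Lie subalgebra over an algebraically closed field of characteristic $0$, and let $0\ne N\in\mathfrak s$ satisfy $N^2=0$.*

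(a) *The algebra $\mathfrak s$ is semisimple, and $N$ lies in one of its simple ideals.*

(b) *If $\mathfrak s$ is simple, and either $g$ is not exceptional or $\mathrm{rk}\,N\le4$, then $\mathfrak s=\mathfrak{sp}_{2g}$.*

*Proof.* (a) An irreducible algebra of traceless matrices is semisimple, and the representation is a tensor product over its simple ideals. If $N$ had two non-zero components $N_1,N_2$, the term $2N_1\otimes N_2$ would survive in $N^2$.

(b) The closure of the orbit of $N$ contains a root vector for the highest root $\alpha$. This vector has square zero and rank at most $\mathrm{rk}\,N$. So the highest weight $\lambda$ satisfies $\langle\lambda,\alpha^\vee\rangle=1$. The representations with this property are the fundamental ones in types $A$ and $C$, the standard and spin ones in types $B$ and $D$, and the smallest ones of $E_6,E_7,F_4,G_2$. Apart from the standard representations of symplectic algebras, the symplectic ones among them are as follows [Bo, Ch. VIII, Tables 1–2].

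| Type | Representation | Dimension | Rank of the root vector |
|---|---|---|---|
| $A_{2b-1}$, $b\ge3$ odd | $\varpi_b$ | $\binom{2b}b$ | $\binom{2b-2}{b-1}$ |
| $B_a$, $a\ge5$, $a\equiv1,2 \bmod 4$ | spin | $2^a$ | $2^{a-2}$ |
| $C_a$, $3\le b\le a$, $b$ odd | $\varpi_b$ | $\binom{2a}b-\binom{2a}{b-2}$ | $\binom{2a-2}{b-1}-\binom{2a-2}{b-3}$ |
| $D_a$, $a\ge6$, $a\equiv2\bmod4$ | half-spin | $2^{a-1}$ | $2^{a-3}$ |
| $E_7$ | $\varpi_7$ | $56$ | $12$ |

In each row, $g$ is exceptional and the rank is at least $5$. ∎

**5.2. Proof of Theorem 5.1 –** *Large primes.* Suppose that $(A_i,S_i)$ satisfy the hypotheses, that $\ell_i\to\infty$, and that the Galois image $G_i$ on $A_i[\ell_i]$ is a proper subgroup of $\mathrm{Sp}_{2g}(\mathbb F_{\ell_i})$.

The subgroup generated by all inertia groups cuts out an unramified extension. Passing to it preserves the hypotheses. So we may assume that $G_i$ is generated by the conjugates of the inertia generators $1+N_v$, where $N_v^2=0$ and the rank of $N_v$ is at most the toric rank at $v$.

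Let $\mathfrak s_i\subset\mathfrak{sp}_{2g}(\overline{\mathbb F}_{\ell_i})$ be the Lie algebra generated by the conjugates of the $N_v$. It is irreducible by Lemma 5.2. Its ultraproduct $\mathfrak s$ is defined over a field of characteristic $0$, so it is a sum of simple ideals, say $t$ of them. By Lemma 5.3(a) and Łoś's theorem, almost every $\mathfrak s_i$ is a corresponding sum of $t$ ideals, and each $N_v$ lies in one of them. These ideals are stable under $G_i$, because $\mathrm{Ad}(1+N)=1+\mathrm{ad}N+\tfrac12(\mathrm{ad}N)^2$ when $N^2=0$.

Lemma 5.2, applied to the trivial subgroup with $2\sigma$ in place of $\sigma$, shows that $N_v\ne0$ for more than half of the $v\in S_i$. Hence one ideal $\mathfrak a_i$ contains a non-zero $N_v$ for at least $|S_i|/2t$ places of $S_i$. Apply Lemma 5.2, with $2t\sigma$, to the normal subgroup generated by inertia at those places. It follows that $\mathfrak a_i$ is irreducible, so $t=1$.

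Lemma 5.3(b) now gives $\mathfrak s_i=\mathfrak{sp}_{2g}$ for almost all $i$. The algebraic group generated by the one-parameter subgroups through the unipotent elements of $G_i$ is therefore $\mathrm{Sp}_{2g}$. For large $\ell_i$, Nori's theorem [No, Theorem B] says that $G_i$ contains all unipotent $\mathbb F_{\ell_i}$-points of this group. They generate $\mathrm{Sp}_{2g}(\mathbb F_{\ell_i})$, a contradiction. So the mod $\ell$ image is full for $\ell>\ell_1(g,\sigma)$, and we may take $\ell_1\ge5$.

*A fixed prime.* Fix $\ell$, and suppose that the index of the $\ell$-adic image tends to infinity along a sequence $(A_i,S_i)$. After an extension of bounded degree, apply Section 3 to $P_i=(A_i\times A_i^\vee)^4$ and the places above $S_i$.

Since $T_\ell P_i\simeq(T_\ell A_i)^8$, we may view $H$ as a subgroup of $\mathrm{Sp}_{2g}(\mathbb Z_\ell)$ acting diagonally. As $P_i$ is isogenous to a power of a simple variety, Corollary 3.3 gives $\mathcal A''=0$. By Proposition 3.2,
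$$\dim\mathrm{End}_{\mathfrak n}(V)=\mathrm{rk}\,\mathrm{End}(\mathcal A)\le\mathrm{rk}\,\mathrm{End}(P_i)=64.$$
So the semisimple algebra $\mathfrak n\subset\mathrm{Lie}(H)$ acts absolutely irreducibly on $\mathbb Q_\ell^{2g}$. It is generated as an ideal by $N$, so it is absolutely simple by Lemma 5.3(a). The rank of $N$ on $\mathbb Q_\ell^{2g}$ is the toric rank of $A_i$ at a place of $S_i$. Hence $\mathfrak n=\mathfrak{sp}_{2g}$ by Lemma 5.3(b).

Thus $H$ contains a principal congruence subgroup $\Gamma(\ell^m)$, with $m\ge2$. For almost all $i$, the Galois image of $A_i$ contains $\Gamma(\ell^m)$ modulo $\Gamma(\ell^{m+1})$. The latter is the Frattini subgroup of $\Gamma(\ell^m)$, so the image contains $\Gamma(\ell^m)$. This is a contradiction.

*All primes together.* Let $G$ be the adelic image. By Serre's lifting lemma [Se], it surjects onto $\prod_{\ell>\ell_1}\mathrm{Sp}_{2g}(\mathbb Z_\ell)$. The elements of $G$ that are trivial at the primes $\ell\le\ell_1$ form a normal subgroup of this product. The quotient is a subquotient of $\prod_{\ell\le\ell_1}\mathrm{Sp}_{2g}(\mathbb Z_\ell)$, so its order involves only primes up to some $\ell_2(g,\sigma)\ge\ell_1$. Since $\mathrm{Sp}_{2g}(\mathbb Z_\ell)$ is generated by its pro-$\ell$ subgroups, $G$ contains $\prod_{\ell>\ell_2}\mathrm{Sp}_{2g}(\mathbb Z_\ell)$.

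Finally, $G\cap\prod_{\ell\le\ell_2}\Gamma(\ell)$ is pro-nilpotent, so it is the product of its projections. Each projection has bounded index by the case of a fixed prime. Hence $I(A)$ is bounded. ∎

**5.3. Proof of Theorem A –** By Lemma 1.1(a), we may replace $A$ by a minimal variety with a polarization of $p$-power degree. This changes neither $I(A)$ nor the bad places, and it preserves the condition $\mathrm{End}_{\bar K}(A)=\mathbb Z$.

If $s(A)>0$, Proposition 2.1 gives $h(A)\le c_1(\gamma+1)s(A)$. Theorem 5.1 then proves (1). Finiteness of $I(A)$ forces $\mathrm{End}_{\bar K}(A)=\mathbb Z$, so (2) also follows when $s(A)>0$.

If $s(A)=0$, then $h(A)\le c_1\gamma$. After an étale extension of bounded degree, $(A\times A^\vee)^4$ defines a map from a proper curve of bounded genus to $M$, whose degree is bounded by (1.3). Such maps are geometric fibres of one smooth proper family of curves mapping to $M$, over a base of finite type over the prime field.

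For $q$ prime to $p$, the cover trivializing the $q$-torsion is finite étale over this family. So the number of its geometric components is locally constant on the base. There are therefore finitely many possibilities for the function sending $q$ to the order of the Galois image on $A[q]$. This function determines the index over the extension. That index is at least $I(A)$, and it is finite whenever $I(A)$ is. This proves (2). ∎
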